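\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\osm}{o^{\mathrm{sm}}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Combinatorial Auctions in Undominated Strategies:\\ A Deterministic $O(\sqrt m)$ Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic auction for $m$ items and bidders with arbitrary monotone valuations that uses polynomial communication and obtains an $O(\sqrt m)$ approximation to the optimal welfare under every profile of undominated strategies. The exponent $1/2$ cannot be improved even for obedient bidders, and the best known deterministic truthful auction has ratio $O(m/\log m)$. On the same domain, deterministic dominant-strategy auctions with polynomial communication have ratio $\Omega(m/\log^2 m)$. This answers, in the communication model, Lavi's question of whether undominated strategies allow better efficient approximations than dominant strategies.
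\end{abstract}

\section{Introduction}

The VCG mechanism sells a set of items optimally, but it needs exponential communication when bidders have general valuations. Without incentives, polynomial communication suffices for an $O(\sqrt m)$ approximation to the optimal welfare, where $m$ is the number of items~\cite{LOS02}. Randomized truthful mechanisms match this ratio~\cite{DNS06}. Deterministic ones are far behind: the best known ratio is $O(m/\log m)$~\cite{QW24,Qiu26}, little better than selling everything as one bundle.

A designer need not insist that each bidder has a best strategy. It is enough that the outcome is good whenever no bidder uses a dominated one. Babaioff, Lavi and Pavlov~\cite{BLP09} developed this approach for combinatorial auctions. They obtained a nearly optimal ratio for \emph{single-value} bidders, who attach the same value to every bundle they desire. Lavi~\cite{Lav07} then asked whether there is any domain in which such an implementation achieves a better efficient approximation than every dominant-strategy implementation. We study this question on the full domain of monotone valuations:
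\begin{center}
\emph{Can a deterministic auction reach the ratio $O(\sqrt m)$ in undominated strategies?}
\end{center}

\paragraph{The setting.} There are $n$ bidders and a set $M$ of $m$ items. Each bidder has a private monotone valuation with integer values between $0$ and a known bound $H$. There is no prior. All messages are public, and a bidder may react to them in any way. A mechanism is efficient if its communication is polynomial in $n$, $m$ and $\log H$.

\paragraph{Limit on the approximation.} For every fixed $\epsilon>0$, a protocol with ratio $m^{1/2-\epsilon}$ needs $2^{m^{\Omega(1)}}$ bits, even with at most $m$ bidders and values in $\{0,1\}$~\cite{Nis02}. Fixing one undominated strategy for each valuation turns a mechanism into a protocol. The limit therefore applies to the following notion.

\begin{definition}
A mechanism has \textbf{ratio $\alpha$ in undominated strategies} if, for every valuation profile and every choice of an undominated strategy by each bidder, its welfare is at least a $1/\alpha$ fraction of the optimum.
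\end{definition}

\paragraph{Main result.} We construct a deterministic mechanism with ratio $17\lceil\sqrt m\rceil$ in undominated strategies that uses $O(n+\sqrt m\log m\log(mH))$ bits (Theorem~\ref{thm:main}). It posts an ascending uniform item price and ends with one sealed-bid round among $O(\sqrt m)$ bidders. We also prove that efficient deterministic dominant-strategy mechanisms have ratio $\Omega(m/\log^2m)$, even when values have $O(\log m)$ bits (Theorem~\ref{thm:dominant}). The two solution concepts are thus separated by a factor $m^{1/2-o(1)}$. We do not resolve whether $O(\sqrt m)$ is achievable deterministically in ex-post equilibrium.

\subsection{Overview of challenges and technical approach}

When messages are public, few actions are dominated. If a bidder still has something to gain later, the others might reward a foolish move and punish a sensible one, and this possibility alone can make the foolish move undominated.

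Agrawal, Balkanski, Mirrokni and Sivan~\cite{ABMS19} faced this obstacle when maximizing revenue in repeated single-item auctions, and we build on their solution. They divide time into epochs and move buyers among a good state, a rest state triggered by a quota, and an irreversible bad state. These states give a lower bound on the utility of one safe strategy and an upper bound on the utility after an unwanted action. Both bounds hold whatever the other buyers do, so comparing them shows that the action is dominated. Our mechanism has the same architecture, but it has no distribution from which to compute prices, and it faces three new difficulties.

First, a bidder may claim a bundle she does not want, just to remain in the auction. We allow each bidder only one claim of a small bundle, made in the good state. She then rests, and afterwards moves to the bad state, where she can compete only for the grand bundle $M$. An unprofitable claim can then pay off only if she values $M$ above its current price. That price equals the price of a whole epoch's quota of items. So either the claims that fill an epoch are all genuine, or one claimant alone is valuable enough to replace them.

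Second, a bidder may claim a modest bundle while hiding a far larger value for another. We can bound her contribution only by her value for $M$, so there must be few such bidders at each price scale. The quota ensures this, together with the rule that bad bidders are called before good ones.

Third, the seller cannot tell which claims are genuine. A final simultaneous round reveals this, because no later move remains with which to reward a lie. The earlier prices serve as floors in this round, so the utility bounds survive. Without simultaneous moves, no ratio below $\min\{n,m\}$ is possible (Proposition~\ref{prop:seq}).

\subsection{Related work}

\paragraph{Undominated strategies.} The closest work is~\cite{BLP09}. For single-value bidders with several private desired bundles, their ascending auction has ratio $\sqrt m$ times a factor polylogarithmic in the value range. The observation that quitting is dominated while a profitable bid remains is central there too. We remove both the single-value assumption and the dependence of the ratio on the range. Their notion of \emph{algorithmic implementation} also asks for an efficient way to improve an arbitrary strategy, which we provide using demand and value queries. Undominated strategies were used for Bayesian revenue maximization in~\cite{CHMS10,ABMS19}.

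Cai, Thomas and Weinberg~\cite{CTW20} use a notion essentially equivalent to algorithmic implementation to bypass computational hardness for submodular bidders. This gives a gap of a different kind: their mechanism is randomized, and it has dominant strategies that are NP-hard to find. Our separation is unconditional and persists when bidders have unlimited computing power.

\paragraph{Truthful combinatorial auctions.} The deterministic ratio $O(m/\sqrt{\log m})$ of~\cite{HKMT04} was improved to $O(m/\log m)$ by Qiu and Weinberg~\cite{QW24}, who showed that this is optimal for maximal-in-range mechanisms. Dobzinski, Nisan and Schapira~\cite{DNS06} balance a sale of $M$ against a uniform item price found by random sampling. We use the same two kinds of sale. Our final round is VCG over a small range, applied to values net of the floor prices.

\paragraph{Hardness of dominant strategies.} Dobzinski, Ron and Vondr\'ak~\cite{DRV22} showed that ratio $m^{1-\epsilon}$ in dominant strategies requires exponential communication, and Qiu~\cite{Qiu26} has recently revisited the subject. We claim no priority for the bound in Theorem~\ref{thm:dominant}. We prove it because our communication grows with $\log H$, so the separation needs a lower bound for short integer values. The proof follows~\cite{DRV22} in comparing sibling branches, reducing to one simultaneous round, and hiding a congested set of items. Proposition~\ref{prop:seq} parallels Ron's bounds for obviously strategy-proof auctions~\cite{Ron24}.

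\section{Preliminaries}

Let $m\ge2$ and $H\ge1$. A valuation is a monotone function $v:2^M\to\{0,\dots,H\}$ with $v(\emptyset)=0$. A bidder's utility is her value for her bundle minus her payment. We write $\OPT$ for the maximum of $\sum_iv_i(O_i)$ over disjoint bundles $O_1,\dots,O_n$. A value query returns $v(S)$. A demand query returns a most profitable bundle at given item prices.

\begin{definition}[Mechanism]
A mechanism is a finite rooted tree. At each internal node some bidders simultaneously send public messages from prefix-free sets of binary strings, and the node has one child for each message profile. Each leaf specifies an allocation and payments. A strategy of a bidder specifies her message at every node where she speaks. The communication is the largest number of bits sent on a path.
\end{definition}

Nodes with one child are contracted, so the depth is at most the communication. A bidder who does not speak at a node is regarded as sending the empty message.

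\begin{definition}[Domination]
Fix bidder $i$ and her valuation. Write $s_i'\succeq s_i$ if $s_i'$ gives her at least the utility of $s_i$ against every strategy profile of the others. If it also gives strictly more against some profile, then $s_i'$ \emph{dominates} $s_i$. A strategy is \emph{undominated} if no strategy dominates it. A strategy $s_i'$ is \emph{dominant} if $s_i'\succeq s_i$ for all $s_i$.
\end{definition}

\begin{remark}\label{rem:finite}
Since the tree is finite, every $s_i$ has an undominated $s_i'\succeq s_i$. Our mechanisms are therefore bounded in the sense of Jackson~\cite{Jac92}, and a guarantee in undominated strategies is never vacuous.
\end{remark}

\begin{definition}[Voluntary mechanism]
A mechanism is \emph{voluntary} if all payments are nonnegative and every bidder, for every valuation, has a strategy with nonnegative utility against all strategies of the others.
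\end{definition}

A \emph{dominant-strategy mechanism with ratio $\alpha$} designates a dominant strategy for each bidder and valuation, and has welfare at least $\OPT/\alpha$ when these strategies are played.

\section{Ascending Price Mechanism}

The mechanism consists of an open phase (Algorithm~\ref{alg:open}) and a closing round (Algorithm~\ref{alg:close}). Its parameters are
\[
k=\lceil\sqrt m\rceil,\qquad \eta=\frac1{2k+1},\qquad q_\ell=2^\ell\eta,\qquad R_\ell=kq_\ell .
\]
Note that $2\le k\le m$. In epoch $\ell$, an item costs $q_\ell$ and the grand bundle costs $R_\ell$. Let $\ell^*$ be the first epoch with $q_\ell>H$. Every bidder is \emph{good}, \emph{resting}, \emph{bad} or \emph{out}. A bidder who is out receives nothing and pays nothing.

\begin{algorithm}[H]
\caption{The open phase}\label{alg:open}
\begin{algorithmic}
\STATE All bidders are good. Set $\ell=0$ and $C=\emptyset$.
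\WHILE{some bidder is good or bad}
\STATE Call the bad bidder of least index or, if there is none, the good bidder of least index.
\STATE The called bidder $i$ takes one of these actions (only the first if $\ell=\ell^*$):
\STATE \qquad \textbf{Exit:} she is out.
\STATE \qquad \textbf{Grand claim:} she claims $M$ at price $R_\ell$.
\STATE \qquad \textbf{Small claim} (if good)\textbf{:} she claims $S_i\subseteq M\setminus C$, with $1\le|S_i|<k$, at price $q_\ell|S_i|$.
\STATE After any claim, $i$ rests and her reserve becomes $r_i=R_\ell$. After a small claim, add $S_i$ to $C$.
\IF{the action was a grand claim, or $|C|\ge k$}
\STATE Epoch $\ell$ \emph{closes}. The claimants of epoch $\ell-1$, if any, become bad.
\STATE Set $\ell=\ell+1$ and $C=\emptyset$.
\ENDIF
\ENDWHILE
\end{algorithmic}
\end{algorithm}

Let $f$ be the final value of $\ell$, so epoch $f$ does not close. The \emph{finalists} are the bidders resting at the end, namely the claimants of epochs $f-1$ and $f$. If a grand claim closed epoch $f-1$, its claimant is the \emph{leader}. If a small claim closed it, all claimants of that epoch are \emph{holders}. In this case there are at least two holders, since each claimed fewer than $k$ items. If $f=0$ there is no leader and no holder.

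The closing round chooses among the following outcomes:
\begin{itemize}[nosep]
\item $o^\emptyset$, in which nothing is sold;
\item $o^i$ for each finalist $i$, in which $i$ receives $M$ at floor price $r_i$;
\item $\osm$, if there are holders, in which each holder $i$ receives $S_i$ at floor price $q_{f-1}|S_i|$.
\end{itemize}
The \emph{surplus} $\pi_i(o)$ is $i$'s value in $o$ minus her floor price in $o$; both are zero if she receives nothing. Put $Z=kH$ and $\delta=\eta/(4k)$. Every surplus is a multiple of $\eta$ in $[-Z,Z]$.

\begin{algorithm}[H]
\caption{The closing round}\label{alg:close}
\begin{algorithmic}
\STATE The finalists simultaneously report multiples of $\delta$:
\STATE \qquad each finalist $i$ reports $b_i(o^i)\in[-2Z,2Z]$, and the leader must report at least $\delta$;
\STATE \qquad each holder $i$ also reports $b_i(\osm)\in[-4Z,4Z]$.
\STATE Set all other $b_i(o)$ to $0$, and write $b_{-i}=\sum_{j\ne i}b_j$.
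\STATE Select an outcome $o$ that maximizes $\sum_ib_i(o)$, breaking ties in a fixed order.
\STATE Charge each finalist $i$ her floor price in $o$, plus $\max_{o'}b_{-i}(o')-b_{-i}(o)$.
\end{algorithmic}
\end{algorithm}

\section{Welfare Analysis: Main Result}

\begin{theorem}\label{thm:main}
The mechanism of Algorithms~\ref{alg:open} and~\ref{alg:close} is deterministic and voluntary, runs in polynomial time, and uses $O(n+\sqrt m\log m\log(mH))$ bits. For all valuations and every profile of undominated strategies, its welfare is at least
\[
\frac{\OPT}{17\lceil\sqrt m\rceil}.
\]
Moreover, every strategy $s_i$ can be transformed into a strategy $\hat s_i\succeq s_i$ such that the same bound holds for every profile of transformed strategies. The moves of $\hat s_i$ are computed in polynomial time from those of $s_i$ with value and demand queries.
\end{theorem}

When bidders have explicit lists of desired bundles with arbitrary values, both queries take polynomial time. The next theorem completes the separation.

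\begin{theorem}\label{thm:dominant}
Let $m$ be sufficiently large, $n=m^3$ and $H=m^8$. Every deterministic voluntary dominant-strategy mechanism with communication at most $\Gamma$, where $\Gamma\ge m$, has ratio $\Omega(m/\log^2\Gamma)$.
\end{theorem}

We prove Theorem~\ref{thm:main} in four steps, outlined below and carried out in the appendix. Theorem~\ref{thm:dominant} is proved in Appendix~\ref{app:dominant}.

\paragraph{General mechanism and utility analysis (Appendix~\ref{app:general}).} Lemma~\ref{lem:count} shows that at most $2k$ bidders are resting or bad at any time. Lemma~\ref{lem:safe} shows that a profitable claim followed by safe play never loses money. Lemma~\ref{lem:hopeless} shows that an unprofitable claim by a bidder who values $M$ below its price never gains money. All three hold for arbitrary behavior of the others.

\paragraph{Undominated strategies in the open phase (Appendix~\ref{app:open}).} Comparing these utility bounds with exit gives two facts. Bidders who exit have low values relative to the current prices (Lemma~\ref{lem:exit}). If some epoch closes, then some final outcome has positive total surplus (Lemma~\ref{lem:claim}).

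\paragraph{Undominated strategies in the closing round (Appendix~\ref{app:close}).} Undominated reports need not be exactly truthful. Lemma~\ref{lem:close} shows that they are accurate enough for the selected outcome to maximize the true total surplus.

\paragraph{Main result (Appendix~\ref{app:main}).} It follows that, if some epoch closes, the welfare is at least $R_f/2$ and at least half of each finalist's value for $M$. The bidders who exit contribute $O(kR_f)$ to the optimum, and there are at most $2k$ finalists.

\begin{thebibliography}{ABMS19}

\bibitem[ABMS19]{ABMS19} S. Agrawal, E. Balkanski, V. Mirrokni, and B. Sivan. Dynamic first price auctions robust to heterogeneous buyers. arXiv preprint, June 2019.

\bibitem[BLP09]{BLP09} M. Babaioff, R. Lavi, and E. Pavlov. Single-value combinatorial auctions and algorithmic implementation in undominated strategies. \emph{Journal of the ACM}, 56(1), 2009.

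\bibitem[CHMS10]{CHMS10} S. Chawla, J. Hartline, D. Malec, and B. Sivan. Multi-parameter mechanism design and sequential posted pricing. In \emph{STOC}, 2010.

\bibitem[CTW20]{CTW20} L. Cai, C. Thomas, and S. M. Weinberg. Implementation in advised strategies: Welfare guarantees from posted-price mechanisms when demand queries are NP-hard. In \emph{ITCS}, 2020. arXiv:1910.04342.

\bibitem[DNS06]{DNS06} S. Dobzinski, N. Nisan, and M. Schapira. Truthful randomized mechanisms for combinatorial auctions. In \emph{STOC}, 2006.

\bibitem[DRV22]{DRV22} S. Dobzinski, S. Ron, and J. Vondr\'ak. On the hardness of dominant strategy mechanism design. In \emph{STOC}, 2022. arXiv:2206.00334.

\bibitem[HKMT04]{HKMT04} R. Holzman, N. Kfir-Dahav, D. Monderer, and M. Tennenholtz. Bundling equilibrium in combinatorial auctions. \emph{Games and Economic Behavior}, 47(1), 2004.

\bibitem[Jac92]{Jac92} M. O. Jackson. Implementation in undominated strategies: A look at bounded mechanisms. \emph{Review of Economic Studies}, 59(4), 1992.

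\bibitem[Lav07]{Lav07} R. Lavi. Computationally efficient approximation mechanisms. In \emph{Algorithmic Game Theory}, pages 301--329. Cambridge University Press, 2007.

\bibitem[LOS02]{LOS02} D. Lehmann, L. O'Callaghan, and Y. Shoham. Truth revelation in approximately efficient combinatorial auctions. \emph{Journal of the ACM}, 49(5), 2002.

\bibitem[Nis02]{Nis02} N. Nisan. The communication complexity of approximate set packing and covering. In \emph{ICALP}, 2002.

\bibitem[Qiu26]{Qiu26} F. V. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773, 2026.

\bibitem[QW24]{QW24} F. V. Qiu and S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. In \emph{STOC}, 2024. arXiv:2404.00831.

\bibitem[Ron24]{Ron24} S. Ron. Impossibilities for obviously strategy-proof mechanisms. In \emph{SODA}, 2024.

\end{thebibliography}

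\appendix

\section{General Mechanism and Utility Analysis}\label{app:general}

\subsection{The number of claimants}

\begin{lemma}\label{lem:count}
In every play:
\begin{enumerate}[label=(\alph*),nosep]
\item each epoch has at most $k$ claims, and $|C|\le k-1$ at every call;
\item at most $2k$ bidders are resting or bad at any time;
\item at most $2k$ bad bidders exit in any one epoch.
\end{enumerate}
\end{lemma}
\begin{proof}
Each claim that does not close its epoch adds at least one item to $C$ and leaves $|C|\le k-1$. This gives (a). The number of resting or bad bidders rises only when a good bidder claims. At that moment nobody is bad, and every resting bidder claimed in the current or the previous epoch. So (b) follows from (a). A bad bidder who exits in an epoch was already bad when it began, which gives (c).
\end{proof}

\subsection{Utility bounds}

The price of a claim has the form $j2^\ell/(2k+1)$ with $1\le j\le k$. This is never an integer, so it never equals a value. A claim is \emph{profitable} if the bidder values the claimed bundle above its price. A claim by $i$ in epoch $\ell$ is \emph{hopeless} if it is not profitable and $v_i(M)<R_\ell$. Every grand claim is either profitable or hopeless.

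If the closing round selects $o$, finalist $i$ has utility
\begin{equation}\label{eq:utility}
\pi_i(o)+b_{-i}(o)-\max_{o'}b_{-i}(o').
\end{equation}
The \emph{truthful} report $b_i=\pi_i$ leads to an outcome that maximizes~\eqref{eq:utility}. It is available to every finalist except a leader whose last claim was hopeless.

\begin{definition}[Safe strategy]
When called, make a profitable claim if one is available, and exit otherwise. In the closing round, report truthfully whenever this is allowed.
\end{definition}

\begin{lemma}\label{lem:safe}
A bidder who makes a profitable claim and then follows the safe strategy has nonnegative utility, whatever the others do.
\end{lemma}
\begin{proof}
If she later exits, her utility is zero. Otherwise she is a finalist whose last claim was profitable, and she reports truthfully. Since $b_{-i}(o^i)=0=b_{-i}(o^\emptyset)$, some outcome $o'\ne o^i$ maximizes $b_{-i}$. In $o'$ she receives either nothing or the bundle of her last claim, so $\pi_i(o')\ge0$. The selected outcome maximizes~\eqref{eq:utility}, whose value at $o'$ is $\pi_i(o')$.
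\end{proof}

\begin{lemma}\label{lem:hopeless}
After a hopeless claim, the claimant's utility is at most zero in every continuation.
\end{lemma}
\begin{proof}
Let $i$ make the claim in epoch $\ell$. She is never good again, and her reserve never falls. She can therefore receive only nothing, or the claimed bundle with its price as the floor, or $M$ with floor at least $R_\ell$. In each case $\pi_i(o)\le0$, and~\eqref{eq:utility} is at most $\pi_i(o)$.
\end{proof}

\section{Undominated Strategies in the Open Phase}\label{app:open}

In this appendix and the next, fix the valuations and a profile of undominated strategies, and consider the resulting play. We repeatedly change one bidder's strategy at a node $a$ of this play and below it. The change matters only if $a$ is reached. It yields a dominating strategy if it is never worse from $a$ onward and is strictly better for one behavior of the others from $a$ onward. Indeed, the others have strategies that follow the actual play up to $a$ and then adopt that behavior.

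\begin{lemma}\label{lem:exit}
Suppose that bidder $i$ exits in epoch $\ell$, when the claimed set is $C$. Then:
\begin{enumerate}[label=(\alph*),nosep]
\item $v_i(M)<R_\ell$;
\item if she was good and $i\ne n$, then $v_i(S)\le q_\ell|S|$ for all $S\subseteq M\setminus C$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\ell=\ell^*$, both parts follow from $q_\ell>H$. Let $\ell<\ell^*$. Exit gives utility zero, so by Lemma~\ref{lem:safe} a profitable claim followed by safe play is never worse. We show that if (a) or (b) fails, such a claim exists and is sometimes strictly better.

If (a) fails, the grand claim is profitable. Suppose that $i$ makes it, that the others exit at all later calls, and that the other finalists report zeros. Then $i$ is the leader, and her utility is $v_i(M)-R_\ell>0$.

Now suppose that (b) fails for $S$. Then $S\neq\emptyset$. By (a), $q_\ell|S|<v_i(S)<kq_\ell$, so $S$ is an available and profitable small claim. Suppose that $i$ makes it. If the epoch does not close, nobody is bad and the good bidder $i+1$ is called next. Let her claim $k-|C\cup S|$ unclaimed items. This is allowed because the number lies between $1$ and $k-1$ and $m\ge k$. In either case a small claim closes epoch $\ell$. Let the others exit at all later calls and report zeros. Then $i$ is a holder, and her utility is at least $v_i(S)-q_\ell|S|>0$.
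\end{proof}

Let $\pi^*=\max_o\sum_i\pi_i(o)$ be the largest total surplus available in the closing round.

\begin{lemma}\label{lem:claim}
If $f\ge1$, then neither the leader nor any holder made a hopeless claim in epoch $f-1$. Consequently $\pi^*>0$.
\end{lemma}
\begin{proof}
Suppose that such a bidder $i$ made a hopeless claim. By Lemma~\ref{lem:hopeless}, exiting instead is never worse. It remains to find a continuation in which her strategy loses money. Let the others follow the actual play up to the closing round.

If $i$ is the leader, let them report zeros. She must report at least $\delta$, so $o^i$ is selected and her utility is $v_i(M)-R_{f-1}<0$.

If $i$ is a holder, let another holder report $\delta$ for $\osm$, and let all remaining reports of the others be zero. If $\osm$ is selected, her utility is $\pi_i(\osm)<0$. If another outcome $o$ is selected, it is $\pi_i(o)-\delta<0$. This proves the first statement.

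A leader $i$ therefore has $\pi_i(o^i)>0$. If there are holders, either all their claims are profitable, so that $\osm$ has positive total surplus, or some holder $i$ has $v_i(M)>R_{f-1}=r_i$, so that $o^i$ does.
\end{proof}

\section{Undominated Strategies in the Closing Round}\label{app:close}

\begin{lemma}\label{lem:close}
If $\pi^*>0$, the selected outcome has total surplus $\pi^*$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:claim}, the truthful report is available to every finalist, and it maximizes~\eqref{eq:utility} for all reports of the others. Hence the actual report $b_i$ has the following property, since otherwise switching to the truth at this node would dominate:
\begin{center}
(P) for all allowed reports of the others, the outcome selected with $b_i$ maximizes $\pi_i+b_{-i}$.
\end{center}
With one finalist, (P) is the lemma. Assume there are at least two, and fix a finalist $i$. Choose another finalist $j$, taking the leader if there is a leader other than $i$. If $\osm$ exists, some holder differs from $i$, so $b_{-i}(\osm)$ can be any multiple of $\delta$ in $[-4Z,4Z]$. Unspecified reports of the others are zero below, and $x^+=\max\{x,0\}$.

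\emph{The report for $M$.} We claim that $|b_i(o^i)^+-\pi_i(o^i)^+|\le\delta$. Otherwise some multiple $\theta$ of $\delta$ lies strictly between the two numbers, and $\delta\le\theta\le2Z$. Let $b_j(o^j)=\theta$ and, if $\osm$ exists, let $b_{-i}(\osm)=-4Z$. Under both $b_i+b_{-i}$ and $\pi_i+b_{-i}$, every outcome other than $o^i$ and $o^j$ scores at most zero. One of the two functions has $o^i$ as its unique maximizer, and the other has $o^j$. This contradicts (P).

\emph{The report for the small bundle.} If $i$ is a holder, we claim that $|b_i(\osm)-\pi_i(\osm)|\le\delta$. Otherwise one of the numbers $\theta=\pi_i(\osm)\pm\delta$ lies strictly between the two. Let $b_j(o^j)=2Z$ and $b_{-i}(\osm)=2Z-\theta$. Under both functions, the best score of an outcome other than $\osm$ is $2Z$. The score of $\osm$ is above $2Z$ under one function and below $2Z$ under the other. This contradicts (P).

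Now consider the actual reports. There are at most $k$ holders, so an outcome of total surplus $\pi^*$ has reported total at least $\pi^*-k\delta$. The selected outcome $o$ has at least this reported total. Since $\pi^*\ge\eta=4k\delta$, that total exceeds $\delta$. Thus $o\ne o^\emptyset$, and if $o=o^i$ then $\pi_i(o^i)>0$ by the first claim. The two claims now give
\[
\sum_i\pi_i(o)\ge\pi^*-2k\delta>\pi^*-\eta .
\]
Total surpluses are multiples of $\eta$, so the left side equals $\pi^*$.
\end{proof}

\section{Proof of the Main Result}\label{app:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Payments are nonnegative, and exiting at the first call gives utility zero, so the mechanism is voluntary. There are at most $\ell^*+1=O(\log(mH))$ epochs. The small claims of one epoch name fewer than $2k$ items in total. Each bidder exits at most once, and the closing round uses $O(k\log(mH))$ bits. This gives the bounds on communication and time.

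Let $\ALG$ be the welfare obtained, and let $(O_1,\dots,O_n)$ be an optimal allocation.

\paragraph{If $f=0$.} By Lemma~\ref{lem:exit}(a), each bidder who exits has $v_i(M)<R_0<1$, so her valuation is zero. There are at most $k$ finalists, all with reserve $R_0$. If $\OPT>0$ then $\pi^*>0$, and by Lemma~\ref{lem:close} the finalist with the largest value for $M$ receives it. Hence $\OPT\le k\cdot\ALG$.

\paragraph{If $f\ge1$.} Write $R=R_f$. By Lemmas~\ref{lem:claim} and~\ref{lem:close}, the selected outcome has total surplus $\pi^*>0$, so it is not $o^\emptyset$. In every other outcome the floor prices sum to at least $R_{f-1}=R/2$. Therefore
\begin{equation}\label{eq:alg}
\ALG\ge R/2+\pi^*.
\end{equation}
We bound $\sum_iv_i(O_i)$ over five groups of bidders, using Lemmas~\ref{lem:count} and~\ref{lem:exit} and the inequality $\sum_{\ell\le f}R_\ell\le2R$.
\begin{enumerate}
\item \emph{Finalists.} Each has $v_i(M)\le r_i+\pi^*$. By~\eqref{eq:alg}, this is at most $\ALG$ for a claimant of epoch $f-1$ and at most $2\ALG$ for a claimant of epoch $f$. The group contributes at most $3k\cdot\ALG$.
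\item \emph{Bidders who exit while bad.} Epoch $\ell$ has at most $2k$ of them, each with $v_i(M)<R_\ell$. They contribute at most $4kR$.
\item \emph{Bidder $n$, if she exits while good.} She contributes at most $R$.
\item \emph{Other bidders who exit while good, with $O_i\cap C\ne\emptyset$ at that time.} Within an epoch, the sets $C$ seen at calls are nested and have size at most $k-1$. The bundles $O_i$ are disjoint, so epoch $\ell$ has at most $k-1$ such bidders, each with $v_i(M)<R_\ell$. They contribute at most $2(k-1)R$.
\item \emph{All remaining bidders.} Lemma~\ref{lem:exit}(b) gives $v_i(O_i)\le q_f|O_i|$. They contribute at most $q_fm\le kR$.
\end{enumerate}
Adding these bounds and using $R\le2\ALG$ gives
\[
\OPT\le3k\cdot\ALG+7kR\le17k\cdot\ALG .
\]

\paragraph{The transformed strategies.} Let $\hat s_i$ follow $s_i$ until the first call at which $s_i$ would make a hopeless claim, or would exit although a profitable claim is available. From that call on, $\hat s_i$ follows the safe strategy. If there is no such call, $\hat s_i$ changes only the closing report, to the truthful one. This is allowed because it made no hopeless claim.

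After a switch in the open phase, $s_i$ would earn at most zero and $\hat s_i$ earns at least zero, by Lemmas~\ref{lem:safe} and~\ref{lem:hopeless}. In the closing round the truth is optimal. Hence $\hat s_i\succeq s_i$.

A transformed strategy never makes a hopeless claim, exits only when no claim is profitable, and reports truthfully. So the conclusions of Lemmas~\ref{lem:exit}--\ref{lem:close} hold for transformed profiles, and the welfare bound follows as above.

Finally, value queries decide whether a given claim is profitable or hopeless. If the grand claim is not profitable, every bundle that is profitable at item price $q_\ell$ has fewer than $k$ items. One demand query, with the items of $C$ priced above $H$, then finds a profitable small claim if there is one.
\end{proof}

\section{Proof of the Lower Bound for Dominant Strategies}\label{app:dominant}

Fix a mechanism as in Theorem~\ref{thm:dominant}, with ratio $\alpha\ge1$. Put
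\[
w=\lceil8\log_2\Gamma\rceil,\qquad d=\Big\lfloor\frac m{64w}\Big\rfloor,\qquad \gamma=2^{1-w},\qquad \Lambda=m^4 .
\]
We assume that $2\alpha(w+20)<d$ and derive a contradiction. This shows that $\alpha\ge\max\{1,d/(2w+40)\}=\Omega(m/w^2)$. The assumption implies $\alpha<m$. Also $n\Gamma\gamma=o(1)$ as $m\to\infty$.

\subsection{The valuations}

A \emph{low type} consists of a set $U$ of $2w-1$ items, a family $\cF$ of $w$-subsets of $U$, and a number $\lambda\in\{\Lambda+1,\dots,2\Lambda\}$. It values a bundle at $\lambda$ if the bundle contains a member of $\cF$, and at zero otherwise. Any two members of $\cF$ intersect. Let $\mu$ be the distribution in which $U$ and $\lambda$ are uniform and each $w$-subset of $U$ joins $\cF$ with probability $1/m$, all independently.

\begin{lemma}\label{lem:avoid}
If $Y\subseteq M$ and $|Y|\le m/64$, then with $\mu$-probability at least $1-\gamma$ some member of $\cF$ is disjoint from $Y$.
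\end{lemma}
\begin{proof}
A union bound gives $\Pr[|U\cap Y|\ge w/2]\le2^{2w}64^{-w/2}=2^{-w}$. Otherwise $|U\setminus Y|=w+r$ with $w/2-1<r<w$, and $U\setminus Y$ has $\binom{w+r}{r}\ge2^r$ subsets of size $w$. The probability that none is in $\cF$ is at most $\exp(-2^{w/2-1}/m)\le2^{-w}$, since $m\le2^{w/8}$ and $m$ is large.
\end{proof}

We also use two valuations $h$ and $h'$. Both give value $2\Lambda+1$ to every nonempty proper subset of $M$. They have $h(M)=K=3m^6$ and $h'(M)=K'=2mK\le H$. Since $\alpha<m$, the designated strategies satisfy the following.
\begin{itemize}
\item[(F1)] A bidder with valuation $h$ receives $M$ if all others are low. Otherwise the welfare would be at most $3m^5=K/m$.
\item[(F2)] A bidder with valuation $h'$ receives $M$ if one other bidder has values at most $K$ and the rest are low. Otherwise the welfare would be at most $2K=K'/m$.
\end{itemize}

\subsection{Consequences of dominance}

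A valuation of bidder $i$ is \emph{consistent} with a node if its designated strategy sends $i$'s messages along the path to that node. It is \emph{assured a profit} at the node if that strategy yields positive utility from there against every behavior of the others.

A bidder is \emph{secure} at a node if some strategy gives her a nonempty bundle from there against every behavior of the others. At most $m$ bidders are secure at any node. Payments are nonnegative, so a bidder is secure if one of her valuations is assured a profit.

\begin{lemma}[cf.~\cite{DRV22}]\label{lem:branch}
Let $a'$ and $a''$ be children of a node that differ only in bidder $i$'s message, and let her valuation $v$ be consistent with $a'$. Every leaf that the designated strategy of $v$ can reach from $a'$ gives $v$ at least as much utility as every leaf below $a''$.
\end{lemma}
\begin{proof}
Let the others follow the path to the parent and send their common messages there. Let them then play toward the first leaf below $a'$ and toward the second leaf below $a''$. Bidder $i$ can reach either leaf, and her dominant strategy reaches the first.
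\end{proof}

\begin{lemma}\label{lem:secure}
Fix a profile of low types with path $a_0,a_1,\dots$, and a bidder $i$ who receives a nonempty bundle. Call a node of the path \emph{exposed} if $h'$ is consistent with it for some bidder other than $i$. If $a_t$ is exposed, then:
\begin{enumerate}[label=(\alph*),nosep]
\item $h'$ is consistent with $a_t$ for bidder $i$;
\item if $a_t$ is not a leaf, $h'$ is not consistent with $a_{t+1}$ for $i$, and $i$ has utility at least $2$, then $i$ is secure at $a_{t+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $i$ receive $A$ at price $p$. The mechanism is voluntary, so $p\le v_i(A)\le2\Lambda$. The exposed nodes form a prefix of the path. We make three observations about valuations of bidder $i$.

(1) Let $a'$ be an exposed node, or a sibling of one that differs from it only in $i$'s message. No $v$ with $v(M)\le K$ is both consistent with $a'$ and assured a profit there. Otherwise give $v$ to $i$, give $h'$ to the bidder $j$ who witnesses exposure, and keep the other types. Play reaches $a'$ and $i$ receives an item, so $j$ does not receive $M$. This contradicts (F2).

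(2) Every $v$ with $v(M)\le K$ and $v(A)>p$ is consistent with every exposed node. If not, $v$ leaves the path for a sibling of an exposed node. By Lemma~\ref{lem:branch}, applied to the actual leaf, it is assured a profit there. This contradicts (1). In particular, (2) applies to $h$.

(3) Suppose that $h'$ is consistent with $a_\tau$ but not with $a_{\tau+1}$, while $h$ is consistent with $a_{\tau+1}$. Then $h$ is assured a profit at $a_{\tau+1}$. To see this, note that by (F1), $h$ receives $M$ against the others' actual types, at a leaf below $a_{\tau+1}$. The price $p'$ there is less than $K$, because $h$ could earn a profit by imitating $v_i$. By Lemma~\ref{lem:branch}, $h'$ earns at least $K'-p'>2\Lambda+1$ in its own branch. That branch therefore has a leaf giving $M$ to $i$ at price at most $p'$. By Lemma~\ref{lem:branch} again, $h$ always earns at least $K-p'>0$ from $a_{\tau+1}$.

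If (a) fails, $h'$ leaves the path at some $a_\tau$ with $a_{\tau+1}$ exposed. Then (2) and (3) contradict (1).

For (b), if $h$ is consistent with $a_{t+1}$, apply (a) and (3). Otherwise consider the valuations $v^{(r)}(S)=\min\{h(S),v_i(S)+r\}$ for $r=0,\dots,K$. They run from $v_i$ to $h$, and all are consistent with $a_t$ by (2). So for some $r$, the valuation $v^{(r)}$ is consistent with $a_{t+1}$ and $v^{(r+1)}$ is not. The actual leaf gives $v^{(r+1)}$ utility at least $2$. By Lemma~\ref{lem:branch}, so does some leaf in its own branch. That leaf gives $v^{(r)}$ utility at least $1$. By Lemma~\ref{lem:branch}, $v^{(r)}$ is assured a profit at $a_{t+1}$.
\end{proof}

\subsection{Reduction to one round}

We walk down from the root, dividing the bidders into \emph{fixed} and \emph{free} ones. Initially all are free. At the current node $a$, of depth $t$, we maintain two invariants.
\begin{itemize}
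\item Fewer than $d$ bidders are fixed. Each has an assigned low type consistent with $a$, while $h'$ is not consistent with $a$ for her. One member of each assigned family has been selected, and the selected sets are disjoint.
\item For each free bidder, $h'$ is consistent with $a$, and the low types not consistent with $a$ have $\mu$-measure at most $t\gamma$.
\end{itemize}
At an internal node $a$, a free bidder \emph{can stay} if some low type consistent with $a$ sends the same message as $h'$. She \emph{talks} if the low types that are consistent with $a$ and send a different message have measure greater than $\gamma$. A free bidder who does not talk can stay, since $(t+1)\gamma\le\Gamma\gamma<1$.

Suppose that some free bidder $j$ can stay, and choose $j$ not to be a talker if possible. Fix the talkers other than $j$ one at a time. Give each a consistent low type whose message differs from that of $h'$. While fewer than $d$ sets have been selected, their union has size at most $dw\le m/64$. By Lemma~\ref{lem:avoid} we can then choose the type to have a member disjoint from that union, and we select this member. Let the remaining free bidders send the message of $h'$, and let the fixed bidders follow their types. This determines a child $a'$.

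We claim that fewer than $d$ bidders are now fixed. Otherwise give $j$ a low type consistent with $a'$. Give all other free bidders one common low type consistent with $a'$, which exists because they do not talk and $n\Gamma\gamma<1$. This profile reaches $a'$, where $h'$ is consistent for $j$. By Lemma~\ref{lem:secure}(a), the fixed bidders receive nothing. At most one bidder of the common type receives positive value. The welfare is thus at most $4\Lambda$, while $\OPT\ge d\Lambda$. This contradicts $4\alpha<d$.

Since $n>d$, some free bidder did not talk, so $j$ did not talk. Both invariants therefore hold at $a'$. The walk ends at a node $a$ that is a leaf, or at which no free bidder can stay.

\subsection{Hardness of the last round}

\begin{proof}[Proof of Theorem~\ref{thm:dominant}]
Keep the types of the fixed bidders. Divide the free bidders into $d$ groups, each of size at least $m^2$. Choose disjoint sets $B,A_1,\dots,A_d\subseteq M$ uniformly at random, with $|B|=w-1$ and $|A_g|=w$. A bidder $i$ in group $g$ has $U_i=B\cup A_g$, and draws $\cF_i$ and $\lambda_i$ independently as in $\mu$. Her type then has law $\mu$. Call her \emph{special} if $A_g\in\cF_i$.

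Each of the following events has probability $1-o(1)$.
\begin{itemize}
\item[(E1)] Play reaches $a$. The failure probability is at most $n\Gamma\gamma$.
\item[(E2)] Every group has a special bidder, so $\OPT\ge d\Lambda$. The failure probability is at most $d(1-1/m)^{m^2}$.
\item[(E3)] Every free bidder who receives positive value has utility at least $2$. To see this, fix everything except $\lambda_i$, and let $\lambda$ be the least value, if any, at which $i$ receives positive value. Her utility there is nonnegative. For $\lambda_i\ge\lambda+2$ it is at least $2$, since she could imitate $\lambda$. The failure probability is thus at most $2n/\Lambda$.
\end{itemize}

Let $z_i$ be the message that $i$'s designated strategy prescribes at $a$, empty if $a$ is a leaf. If $a$ is a leaf, let $W$ be the set of bidders with nonempty bundles there. Otherwise let $W$ be the set of bidders secure at the child determined by $z=(z_i)_i$. In both cases $W$ is a function of $z$, and $|W|\le m$.

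Under (E1) and (E3), every bidder who receives positive value is a free bidder in $W$. Indeed, $h'$ is consistent with $a$ for at least two free bidders, so $a$ is exposed whichever bidder we consider. Fixed bidders receive nothing by Lemma~\ref{lem:secure}(a). If $a$ is internal, no free bidder can stay, so Lemma~\ref{lem:secure}(b) applies.

We next show that $W$ contains few special bidders. For a free bidder $i$ and a $w$-subset $S$ of $U_i$, let $\rho_i(S)=\Pr[S\in\cF_i\mid U_i,z_i]$. Given $U_i$, the indicators of the events $S\in\cF_i$ are independent. Their mutual informations with $z_i$ therefore sum to at most the entropy of $z_i$, which is at most $\Gamma$. In terms of the binary relative entropy $D$, measured in nats,
\[
\mathbb E\Big[\sum_S D\big(\rho_i(S)\,\big\|\,1/m\big)\Big]\le\Gamma .
\]
For $\rho>2/m$ we have $D(\rho\|1/m)\ge\rho\ln(m\rho)-\rho+1/m\ge1/(3m)$. Given $U_i$, the set $A_g$ is independent of $(\cF_i,\lambda_i)$ and uniform among $\binom{2w-1}{w}\ge2^{w-1}$ sets. Hence $\Pr[\rho_i(A_g)>2/m]\le3m\Gamma2^{1-w}$. By a union bound, with probability $1-o(1)$ every free bidder has $\rho_i(A_g)\le2/m$ for her group $g$.

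Given $B,A_1,\dots,A_d$, the types are independent. So, given these sets and $z$, bidder $i$ is special with probability $\rho_i(A_g)$. On the event just described, the conditional expected number of special bidders in $W$ is at most $2$. By Markov's inequality, $W$ has at most $20$ special bidders with probability at least $0.9-o(1)$.

Some realization has this property together with (E1)--(E3). A free bidder who is not special and receives positive value must receive an item of $B$, so there are at most $w-1$ such bidders. The welfare is therefore less than $2\Lambda(w+20)$, while $\OPT\ge d\Lambda$. This contradicts $2\alpha(w+20)<d$.
\end{proof}

\section{Regarding the Need for Simultaneous Moves}

\begin{proposition}\label{prop:seq}
Let $N=\min\{n,m\}\ge2$ and $H\ge N^2(N+1)$. A voluntary mechanism in which one bidder speaks at each node has ratio at least $N$ in undominated strategies, regardless of its communication.
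\end{proposition}
\begin{proof}
We use the following fact. Suppose that $s_i'\succeq s_i$, and that the two strategies first differ at node $a$ along the play of $(s_i,s_{-i})$. Then from $a$ onward, $s_i'$ always earns at least the utility of that play. This holds because the others can follow $s_{-i}$ outside the branch chosen by $s_i'$ and behave arbitrarily inside it.

Suppose that the ratio is below $N$. Let bidder $i\le N$ have value $1$ for the bundles containing item $i$, and let all other values be zero. By Remark~\ref{rem:finite}, choose undominated strategies $s$ that guarantee nonnegative utility. Let $P$ be their path. The welfare exceeds $1$, so two bidders, say $1$ and $2$, receive their items at price at most $1$.

Let $v_i^g$ have value $g$ for $M$, value $2$ for other bundles containing item $i$, and value zero otherwise. Put $K=N(N+1)$. For $i\in\{1,2\}$, choose an undominated $t_i\succeq s_i$ for $v_i^K$, and an undominated $t_i'\succeq t_i$ for $v_i^{NK}$. The ratio forces each of these strategies to win $M$ against $s_{-i}$, so each leaves $P$. Since $t_i$ earns at least $1$, it pays at most $K-1$. By symmetry, assume that $t_1'$ leaves $P$ before $t_2'$.

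Let bidder $2$ have valuation $v_2^{NK}$ and play $t_2'$, and let bidders $3,\dots,n$ play as before. We find an undominated strategy for $v_1^K$ that earns at least $1$ against them. If $t_1$ leaves $P$ no later than $t_1'$, then $t_1$ does so, by the fact above. Otherwise the fact, applied to $t_1'\succeq t_1$, shows that $t_1'$ wins $M$ at price at most $K-1$. We then take any undominated $t_1''\succeq t_1'$ for $v_1^K$.

In either case bidder $2$ does not receive $M$. The welfare is at most $K$, while $\OPT\ge NK$, a contradiction.
\end{proof}

\end{document}
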